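\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Ct}{\widetilde{\mathbb{C}}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EH}{\mathcal{E}(\mathcal{H})}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Frac}{\operatorname{Frac}}

\title{Quotients and Roots of $E$-Functions\\ Controlled by Growth at Infinity}
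\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Jossen's conjecture that an entire quotient of two $E$-functions is an $E$-function. More generally, we prove that every entire function which is algebraic over the ring of $E$-functions is itself an $E$-function. These are the analogues, for Siegel's $E$-functions, of Ritt's theorems of 1929 on exponential sums. One consequence is that an $E$-function whose zeros all have multiplicity divisible by $m$ is the $m$th power of an $E$-function. The proof rests on comparing exponential terms at infinity over a complex analogue of a Hardy field.
\end{abstract}

\section{Introduction}

Let $\Qb$ be the field of algebraic numbers in $\C$. A power series or a meromorphic function is \emph{holonomic} if it satisfies a nonzero linear differential equation with coefficients in $\C(z)$. An \emph{$E$-function} is a holonomic series
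$$f(z)=\sum_{n\ge 0}a_n\frac{z^n}{n!},\qquad a_n\in\Qb,$$
for which there is $C>0$ such that, for every $n$, the Galois conjugates of $a_n$ have modulus at most $C^{n+1}$ and $a_0,\dots,a_n$ have a common denominator at most $C^{n+1}$. Examples are $e^z$ and the Bessel function $J_0$. Each $E$-function is entire of exponential type, and its coefficients lie in a number field. The $E$-functions form a ring, which we denote by $\E$.

Division usually destroys holonomy: if $g$ and $1/g$ are both holonomic, then $g'/g$ is algebraic \cite{HS}. The following conjecture of Jossen, recorded by Fischler and Rivoal \cite{FR2}, says that in $\E$ poles are the only obstruction.
\begin{quote}
Let $f$ and $g\neq0$ be $E$-functions. If $f/g$ is entire, then $f/g$ is an $E$-function.
\end{quote}
We refer to this statement as \emph{Jossen's conjecture}. Jossen also proposed a companion statement about common zeros, which we do not treat; see Remark \ref{rem:limits}.

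The closest earlier results are these.
\begin{enumerate}
\item An entire quotient of two exponential sums $\sum c_je^{\lambda_jz}$ with constant coefficients is an exponential sum. So is every entire function that is algebraic over the ring of such sums.
\item If the $c_j$ are allowed to be polynomials, then an entire quotient is a sum of the same kind divided by a polynomial.
\item Jossen's conjecture holds when $g$ is a polynomial.
\item A further special case of the conjecture is known, as is a partial description of the $E$-functions whose zeros all have the same multiplicity.
\end{enumerate}
The results in (1) are Ritt's \cite{Rit1,Rit2}. For (2) see Berenstein and Dostal \cite{BD}. Result (3) is due to Beukers \cite{Beu}, building on Andr\'e \cite{And2}, and (4) is due to Fischler and Rivoal \cite{FR2}. We know of no earlier proof of the conjecture in general, or of the weaker assertion that $f/g$ is holonomic.

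We shall prove the conjecture together with its extension from quotients to arbitrary algebraic functions. Let $h$ be meromorphic on $\C$, with finitely many poles, and assume that
\begin{equation}\label{eq:P}
A_0+A_1h+\dots+A_dh^d=0,\qquad A_0,\dots,A_d\in\E,\quad A_d\neq0 .
\end{equation}
We obtain the following conclusions.
\begin{enumerate}
\item In suitable sectors of opening greater than $\pi$, the function $h$ is a finite sum of exponentials with coefficients of polynomial growth (Section 2).
\item The function $h$ is holonomic (Section 3).
\item There is a nonzero $q\in\Qb[z]$ for which $qh\in\E$, and $h\in\E$ if $h$ is entire (Theorem \ref{thm:main} in Section 4).
\end{enumerate}
Jossen's conjecture is the case $d=1$. It is stated with other consequences in Section 5.

Our starting point is an idea that Benedetto and Bourouihiya \cite[Section 2]{BB} used for finite Gabor systems. If the coefficients of a sum of exponentials have germs in a Hardy field, then the coefficients can be compared at infinity, and the dominant part of the sum cannot be cancelled by the rest. We carry this principle to sectors and use it repeatedly, removing one dominant term of $h$ at a time. Showing that an exponential expansion must terminate is also Ritt's strategy. The difficulty for $E$-functions is that the coefficients exist only in sectors and change from one sector to the next. Section 3 overcomes this with derivations taken from Ramis's exponential torus \cite[Chapter 8]{PS}.

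Four known facts are needed throughout. The first is Andr\'e's theorem on $E$-operators \cite[Theorems 4.2 and 4.3]{And2}; for the summability see also \cite{FR1}.

\begin{proposition}\label{prop:andre}
Every $E$-function is annihilated by a nonzero operator $L\in\Qb[z][d/dz]$ with the following properties.
\begin{enumerate}[(a)]
\item $L$ has no singularity in $\C\setminus\{0\}$, and $0$ is at worst a regular singularity with rational exponents.
\item At $\infty$, $L$ has a basis of formal solutions which are finite sums of terms $e^{\lambda z}z^\alpha(\log z)^ju(1/z)$. Here $\lambda\in\Qb$, $\alpha\in\Q$, $j\ge0$, and $u$ is a power series that is $1$-summable in all but finitely many directions modulo $2\pi$.
\end{enumerate}
\end{proposition}

For a finite place $v$ of a number field $K$, lying over the prime $p$, we normalize $|p|_v=1/p$. We extend $|\cdot|_v$ to $K(z)$ as the Gauss norm, and to matrices by taking the maximum over the entries. Put $\vartheta=z\,d/dz$. The second fact is the Chudnovsky theorem on $G$-functions combined with Katz's theorem on exponents; see \cite{And1,DGS}.

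\begin{proposition}\label{prop:chud}
Let $\sum a_kz^k/k!$ be a nonzero $E$-function with coefficients in $K$, and let $r$ be the least order of a differential equation over $K(z)$ for $y=\sum a_kz^k$. Let $Y$ be the column $(y,\vartheta y,\dots,\vartheta^{r-1}y)$, and define $B_k\in M_r(K(z))$ by $z^kY^{(k)}/k!=B_kY$. Then $B_1$ has no pole at $0$, the eigenvalues of $B_1(0)$ are rational, and
$$\sum_v\ \max_{k\le n}\log^+|B_k|_v=O(n),$$
where the sum is over the finite places of $K$.
\end{proposition}

\begin{proposition}\label{prop:beukers}
If $f\in\E$ vanishes at $\xi\in\Qb$, then $f(z)/(z-\xi)\in\E$.
\end{proposition}

This is elementary for $\xi=0$, and it is \cite[Proposition 4.1]{Beu} otherwise.

\begin{proposition}\label{prop:type}
Let $A_0,\dots,A_d$ be entire functions of exponential type with $A_d\ne0$, and let $h$ be a meromorphic solution of $\sum A_ih^i=0$. Then $A_dh$ is entire of exponential type. If $h$ has finitely many poles, then there is $\tau>0$ such that $|h(z)|\le e^{\tau|z|}$ for all large $|z|$.
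\end{proposition}

Indeed, the equation gives $|A_dh|\le\sum|A_i|$, and an entire quotient of functions of exponential type has exponential type by Lindel\"of's theorem \cite{Boa}.

We write $\partial=d/dz$, and $\Ct$ for the Riemann surface of the logarithm. The completed algebraic closure of $\Q_p$ is $\C_p$, and $s_p(k)$ is the sum of the digits of $k$ in base $p$. Thus $k!$ has $p$-adic valuation $(k-s_p(k))/(p-1)$, and $s_p(k)/(p-1)\le 1+\log_pk$ for $k\ge1$.

\section{Moderate Fields and Exponential Sums}

Fix an open interval $J\subseteq\R$ whose length satisfies $\pi<|J|<2\pi$, and set
$$S_R=\{z\in\Ct:\ \arg z\in J,\ |z|>R\}.$$
In this section a property holds \emph{ultimately} if it holds on some $S_R$. Identifying meromorphic functions that are ultimately equal, we obtain a field of germs $\mathcal{M}_J$.

\begin{definition}
A subfield $\HH\subseteq\mathcal{M}_J$ is \emph{moderate} if it contains $\C(z)$, is closed under differentiation, and each of its elements is ultimately holomorphic and bounded by a power of $|z|$.
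\end{definition}

Moderate fields play the part of Hardy fields. If $c\in\HH$ is nonzero, then the definition applies to both $c$ and $1/c$. Hence $c$ ultimately has no zeros, and
\begin{equation}\label{eq:mod}
\log|c(z)|=O(\log|z|).
\end{equation}
We denote by $\EH$ the ring of finite sums $\sum c_\lambda e^{\lambda z}$ with $\lambda\in\Qb$ and $c_\lambda\in\HH$.

\begin{proposition}\label{prop:closure}
Every moderate field is contained in an algebraically closed moderate field for the same interval $J$.
\end{proposition}

\begin{proof}
Let $P\in\HH[T]$ be monic and irreducible. On some $S_R$ its coefficients are holomorphic and its discriminant has no zeros. Since $S_R$ is simply connected, the roots of $P$ are holomorphic functions on $S_R$. They are ultimately bounded by a power of $|z|$ because the coefficients are. The derivative of a root $c$ belongs to $\HH(c)$. Thus the elements of $\mathcal{M}_J$ that are algebraic over $\HH$ form the required field.
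\end{proof}

\begin{example}\label{ex:borel}
Take finitely many operators as in Proposition \ref{prop:andre}, and let $\theta\in\R$ be a direction in which all the series $u$ in their formal solutions are $1$-summable. Summation in the direction $\theta$ is an injective homomorphism of differential algebras. Each sum has its series as asymptotic expansion in a sector centered at $\theta$ of opening greater than $\pi$; see \cite[Chapter 7]{PS}. Choose $J$ centered at $\theta$, with $\pi<|J|<2\pi$, so that $\overline J$ lies inside all of these finitely many sectors.

Let $\mathcal{A}$ be the $\C$-algebra generated by these sums, their derivatives, the powers $z^\alpha$ with $\alpha\in\Q$, and $\log z$. An element of $\mathcal{A}$ is a finite sum
$$\sum z^\alpha(\log z)^ju_{\alpha,j},\qquad \alpha\in\Q\cap[0,1),$$
in which each $u_{\alpha,j}$ is the sum of a Laurent series in $1/z$. A nonzero $u_{\alpha,j}$ has a nonzero series, so distinct nonzero terms have distinct orders of growth. Consequently, every nonzero element of $\mathcal{A}$ is asymptotic to some $cz^\beta(\log z)^j$ with $c\ne0$, uniformly for $\arg z\in J$. The fraction field of $\mathcal{A}$ is therefore moderate.

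Summing a formal basis of solutions gives a basis of actual solutions. By Proposition \ref{prop:closure}, we conclude that \emph{there is an algebraically closed moderate field $\HH$ on $J$ such that all solutions of the given operators belong to $\EH$.} For $J_0$, this is the decomposition into two Hankel functions $c_\pm(z)e^{\pm iz}$.
\end{example}

Now fix $\phi\in J$ such that $J\subseteq(\phi-\pi,\phi+\pi)$ and such that
$$\ell(\lambda)=\re(\lambda e^{i\phi})$$
is injective on $\Qb$. The first condition holds near the midpoint of $J$, and the second excludes only countably many $\phi$. A \emph{thin sector} is a set $\{|\arg z-\phi|<\varepsilon,\ |z|>R\}$. The \emph{leading exponent} of a sum $\sum c_\lambda e^{\lambda z}$ is the $\lambda$ with $c_\lambda\ne0$ for which $\ell(\lambda)$ is largest.

The next lemma is our form of the principle from \cite{BB}.

\begin{lemma}\label{lem:lead}
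Let $\HH$ be moderate, and let $u\in\EH$ be given by a sum with leading exponent $\lambda$. Then, on some thin sector,
$$\log|u(z)|=\re(\lambda z)+O(\log|z|).$$
In particular, the functions $e^{\lambda z}$, $\lambda\in\Qb$, are linearly independent over $\HH$.
\end{lemma}

\begin{proof}
There are $\delta>0$ and a thin sector on which $\re((\lambda'-\lambda)z)\le-\delta|z|$ for every other exponent $\lambda'$ of the sum. By \eqref{eq:mod}, we have $u=c_\lambda e^{\lambda z}(1+o(1))$ there. A second use of \eqref{eq:mod} gives the estimate.
\end{proof}

\begin{lemma}\label{lem:D}
Let $\HH$ be moderate. The formula
$$D\Big(\sum c_\lambda e^{\lambda z}\Big)=\sum\lambda c_\lambda e^{\lambda z}$$
defines a derivation of $\Frac\EH$. It commutes with $\partial$, and its kernel is $\HH$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:lead}, $D$ is well defined on $\EH$. It is a derivation commuting with $\partial$, and these properties pass to the fraction field.

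Suppose that $D(u/w)=0$, where $u,w\in\EH$ have leading terms $ae^{\lambda z}$ and $be^{\lambda' z}$. The coefficient of $e^{(\lambda+\lambda')z}$ in $wDu-uDw$ is $(\lambda-\lambda')ab$, so $\lambda=\lambda'$. The quotient $(u-(a/b)w)/w$ is also in the kernel, and its numerator has no term with exponent $\lambda'$. By what we have just shown, that numerator is zero. Hence $u/w=a/b\in\HH$.
\end{proof}

\begin{theorem}\label{thm:sector}
Let $\HH$ be an algebraically closed moderate field. Assume that $h$ is ultimately holomorphic, that ultimately $|h(z)|\le e^{\tau|z|}$ for some $\tau>0$, and that $h$ is algebraic over $\EH$. Then $h\in\EH$.
\end{theorem}

\begin{proof}
In parts \emph{i} and \emph{ii} we expand $h$ in a series of exponentials near the direction $\phi$. In parts \emph{iii} and \emph{iv} we use the whole interval $J$ to show that the series is finite.

\emph{i.} Let $P\in\EH[T]$ be a nonzero polynomial of least degree with $P(h)=0$. Let $d$ be its degree and $a$ its leading coefficient. Then $P$ is irreducible over $\Frac\EH$, so its roots are distinct.

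Let $\widehat{\mathcal{E}}$ be the field of formal series $y=\sum_{\lambda\in\Qb}c_\lambda e^{\lambda z}$, $c_\lambda\in\HH$, such that for every $t\in\R$ only finitely many nonzero terms have $\ell(\lambda)\ge t$. Write $y^{[t]}\in\EH$ for the sum of those terms. The field $\widehat{\mathcal{E}}$ is complete for the valuation that assigns to a series with leading exponent $\lambda$ the value $-\ell(\lambda)$. Its value group is divisible, and its residue field $\HH$ is algebraically closed of characteristic zero. Therefore $\widehat{\mathcal{E}}$ is algebraically closed \cite{EP}, and
$$P(T)=a\prod_{j=1}^d(T-y_j),\qquad y_1,\dots,y_d\in\widehat{\mathcal{E}}\ \text{ distinct}.$$

\emph{ii.} As $t\to-\infty$, the coefficients of $P(T)-a\prod_j(T-y_j^{[t]})$ tend to zero in the valuation. Evaluate this polynomial at $h$, and use Lemma \ref{lem:lead} together with the bound on $h$. We find that for every $s\in\R$ there are $t\le s$ and a thin sector $\Sigma$ on which
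\begin{equation}\label{eq:prod}
\prod_{j=1}^d\big|h-y_j^{[t]}\big|\le e^{ds|z|}.
\end{equation}
Assume that $s<\ell(\lambda)$ whenever $\lambda$ is the leading exponent of a difference $y_i-y_j$ with $i\ne j$. After shrinking $\Sigma$, Lemma \ref{lem:lead} gives $|y_i^{[t]}-y_j^{[t]}|>2e^{s|z|}$ on $\Sigma$ for $i\neq j$. Thus the relatively closed sets
$$\{z\in\Sigma:\ |h-y_j^{[t]}|\le e^{s|z|}\},\qquad j=1,\dots,d,$$
are disjoint. They cover $\Sigma$ by \eqref{eq:prod}. Since $\Sigma$ is connected, one of them equals $\Sigma$.

Some index $j$ occurs for arbitrarily negative $s$; put $y=y_j$ for that index. Then, for arbitrarily negative $s$, there are $t\le s$ and a thin sector on which
\begin{equation}\label{eq:approx}
|h-y^{[t]}|\le e^{s|z|}.
\end{equation}

\emph{iii.} Suppose that $y$ has infinitely many nonzero terms. Write $y=\sum_{n\ge1}c_ne^{\lambda_nz}$, where $c_n\ne0$ and $\ell(\lambda_n)$ decreases strictly to $-\infty$. Put
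$$h_n=h-\sum_{m<n}c_me^{\lambda_mz}.$$
Choose $s<\ell(\lambda_n)$ in \eqref{eq:approx}. The sum $y^{[t]}-\sum_{m<n}c_me^{\lambda_mz}$ has leading exponent $\lambda_n$, so Lemma \ref{lem:lead} yields
\begin{equation}\label{eq:hn}
\log|h_n(z)|=\re(\lambda_nz)+O(\log|z|)
\end{equation}
on a thin sector. We prove by induction on $n$ that
\begin{equation}\label{eq:bound}
\forall\psi\in J,\qquad \re(\lambda_ne^{i\psi})\le\tau .
\end{equation}

Assume \eqref{eq:bound} for all smaller indices. Then $h_n$ is ultimately holomorphic and bounded by $|z|^Ne^{\tau|z|}$ for some $N$. Hence the indicator
$$I(\psi)=\limsup_{x\to\infty}\frac1x\log\big|e^{-\lambda_nxe^{i\psi}}h_n(xe^{i\psi})\big|$$
satisfies $I(\psi)\le\tau-\re(\lambda_ne^{i\psi})$ on $J$. By \eqref{eq:hn}, $I$ vanishes near $\phi$.

Suppose that $I(\psi)<0$ for some $\psi\in J$. Choose $\psi'$ on the other side of $\phi$, so close to $\phi$ that $I(\psi')=0$ and $|\psi-\psi'|<\pi$. By the Phragm\'en--Lindel\"of theorem, $I$ is trigonometrically convex \cite[Chapter 5]{Boa}. Applying this between $\psi'$ and $\psi$ gives $I(\phi)<0$, which is false. Thus $I\ge0$ on $J$, and \eqref{eq:bound} follows.

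\emph{iv.} Since $|J|>\pi$, the inequalities \eqref{eq:bound} confine all the $\lambda_n$ to a bounded subset of $\C$. This contradicts $\ell(\lambda_n)\to-\infty$. Therefore $y\in\EH$. The irreducible polynomial $P$ now has a root in $\EH$, so $d=1$ and $h=y$.
\end{proof}

\begin{remark}
The hypothesis $|J|>\pi$ is needed. The function $1/(2+e^{-z})$ is bounded and holomorphic in the right half-plane, but its exponential expansion is infinite.
\end{remark}

\section{Holonomy for Functions with Finitely Many Poles}

Each sector provides a derivation $D$, and Theorem \ref{thm:sector} shows that the iterates $D^nh$ span a finite-dimensional space. We need one finite-dimensional space that serves for all sectors at once. The following lemma supplies it. It is a form of a result of Fernando and Kac, see \cite{Fer}, and we include the proof.

\begin{lemma}\label{lem:lie}
Let $\mathfrak g$ be a finite-dimensional complex Lie algebra of endomorphisms of a vector space $M$, and let $h\in M$. Put
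$$\mathcal{X}=\{x\in\mathfrak g:\ \dim\C[x]h<\infty\}.$$
The smallest subspace of $M$ that contains $h$ and is stable under $\mathcal{X}$ is finite-dimensional.
\end{lemma}

\begin{proof}
For $x,y\in\mathfrak g$ and $m\in M$ we have
\begin{equation}\label{eq:ad}
x^nym=\sum_{k=0}^n\binom nk\big((\operatorname{ad}x)^ky\big)x^{n-k}m .
\end{equation}
Thus $\C[x]ym$ lies in the span of $\mathfrak g\,\C[x]m$, and the vectors $m$ with $\dim\C[x]m<\infty$ form a $\mathfrak g$-submodule. Let $M_0$ be the $\mathfrak g$-module generated by $h$. It follows that $\mathcal{X}$ is exactly the set of elements of $\mathfrak g$ that act locally finitely on $M_0$.

Let $x,y\in\mathcal{X}$ and $t\in\C$. Then $e^{tx}$ is defined on $M_0$, and \eqref{eq:ad} shows that $e^{t\operatorname{ad}x}y$ acts on $M_0$ as $e^{tx}ye^{-tx}$. Hence $e^{t\operatorname{ad}x}y\in\mathcal{X}$. Differentiating at $t=0$, we see that $[x,y]$ lies in the span $\mathfrak s$ of $\mathcal{X}$. Therefore $\mathfrak s$ is a Lie subalgebra.

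Choose a basis $x_1,\dots,x_r$ of $\mathfrak s$ from $\mathcal{X}$. By the Poincar\'e--Birkhoff--Witt theorem, the $\mathfrak s$-module generated by $h$ is spanned by $\C[x_1]\cdots\C[x_r]h$. This span is finite-dimensional, because each $x_j$ is locally finite on $M_0$.
\end{proof}

\begin{theorem}\label{thm:holonomic}
Let $h\neq0$ be meromorphic on $\C$, with finitely many poles, and assume that $h$ satisfies \eqref{eq:P}. Then $Lh=0$ for some monic $L\in\C(z)[\partial]$ all of whose solutions are meromorphic on $\Ct$.
\end{theorem}

\begin{proof}
\emph{i.} For each $i$, choose an operator $L_i$ annihilating $A_i$ as in Proposition \ref{prop:andre}. Its solution space $V_i$ consists of holomorphic functions on $\Ct$. Let $F$ be the field generated over $\C(z)$ by the elements of all the $V_i$ and their derivatives, and put $M=F(h)$. Since $h$ is algebraic over $F$, the field $M$ is closed under $\partial$. It consists of meromorphic functions on $\Ct$.

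The monodromy $(\mu f)(z)=f(ze^{2\pi i})$ preserves each $V_i$ and fixes $h$. It is therefore an automorphism of $M$ that commutes with $\partial$ and fixes $\C(z)$.

Let $\mathfrak g$ be the Lie algebra of derivations of $M$ that vanish on $\C(z)$ and commute with $\partial$. Every $x\in\mathfrak g$ commutes with $L_i$, so it preserves $V_i$. Its restrictions to the $V_i$ determine it on $F$, and hence on the algebraic extension $M$. Thus $\mathfrak g$ is finite-dimensional.

\emph{ii.} Let $\theta$, $J$, and $\HH$ be as in Example \ref{ex:borel} for the operators $L_0,\dots,L_d$. By Proposition \ref{prop:type} and Theorem \ref{thm:sector}, we have $h\in\EH$. Passing to germs thus embeds $M$ in $\Frac\EH$.

Let $D_\theta$ be the derivation of Lemma \ref{lem:D}. It commutes with each $L_i$, so it preserves each $V_i$, and hence it preserves $F$. Applying it to the minimal equation of $h$ over $F$, we obtain $D_\theta h\in M$. Therefore $D_\theta$ restricts to an element of $\mathfrak g$. Moreover, $h$ is a finite sum of eigenvectors of $D_\theta$ in $\EH$. Consequently $D_\theta$ belongs to the set $\mathcal{X}$ of Lemma \ref{lem:lie}.

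\emph{iii.} Let $W\subseteq M$ be the smallest subspace that contains $h$ and is stable under $\mathcal{X}$. By Lemma \ref{lem:lie}, it has a finite dimension $r$. Conjugation by $\mu$ preserves $\mathfrak g$. Since $\mu h=h$, it also preserves $\mathcal{X}$, and so $\mu W=W$.

The Wronskian of a basis of $W$ is nonzero. Hence there is a unique operator
$$L=\partial^r+\sum_{j<r}b_j\partial^j,\qquad b_j\in M,$$
that annihilates $W$, and no nonzero operator of smaller order annihilates $W$. Uniqueness gives $\mu b_j=b_j$. For $w\in W$, apply $D_\theta$ to $Lw=0$. Since $D_\theta w\in W$, we get
$$\forall w\in W,\qquad \sum_{j<r}(D_\theta b_j)\,\partial^jw=0 .$$
Therefore $D_\theta b_j=0$ for every $j$ and every admissible $\theta$.

\emph{iv.} It remains to show that each $b_j$ is rational. Here we follow the proof of Ramis's density theorem \cite[Chapter 8]{PS}. Since $\mu b_j=b_j$, the function $b_j$ is meromorphic on $\C\setminus\{0\}$.

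By Lemma \ref{lem:D}, $b_j$ belongs to the moderate field attached to each admissible $\theta$. Finitely many of the corresponding intervals $J$ cover $[0,2\pi]$. Thus $b_j$ is holomorphic and bounded by a power of $|z|$ for all large $|z|$, and so it is meromorphic at $\infty$.

Near $0$, Proposition \ref{prop:andre}(a) embeds $M$ in $F_0(\log z)$, where $F_0$ is the field of convergent Laurent series in $z^{1/N}$ for some $N$. The automorphism $\mu^N$ fixes $F_0$ and adds $2\pi iN$ to $\log z$, so its fixed field is $F_0$. Hence $b_j\in F_0$. Being single-valued, $b_j$ is meromorphic at $0$.

We conclude that $L\in\C(z)[\partial]$. Its solution space is $W\subseteq M$, which contains $h$.
\end{proof}

\section{The Arithmetic Conditions and the Main Theorem}

We must still bound the conjugates and the denominators of the Taylor coefficients of $h$. When $d>1$ we use the following result; see \cite[Theorem 6.3.2]{Ber}, and compare \cite{DR}. It is not needed for quotients.

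\begin{theorem}[Tame coverings of a disc]\label{thm:tame}
Let $\OO$ be the ring of power series over $\C_p$ that converge on a closed disc $|t|\le\rho$, where $\rho\in p^{\Q}$. Let $Q$ be an irreducible polynomial of degree less than $p$ over $\Frac\OO$. If $Q$ splits into linear factors over $\C_p((t-t_0))$ for every point $t_0$ of the disc, then $Q$ has degree one.
\end{theorem}

In geometric terms, $Q$ defines a connected finite \'etale covering of the disc whose Galois closure has degree prime to $p$, and every such covering is trivial.

The definition of an $E$-function controls all primes together at a given index. We also need to control all indices together at a given prime. Estimates of this kind are familiar for $G$-functions \cite{And1,DGS}, and the proof below uses the methods of that theory.

\begin{lemma}\label{lem:padic}
Let $\sum a_kz^k/k!$ be an $E$-function with coefficients in a number field $K$. There are a constant $c\ge1$, a finite set $S$ of finite places, and numbers $\gamma_v(n)\ge0$, for $v\notin S$ and $n\ge1$, with the following properties. Here $p$ is the prime below $v$.
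\begin{enumerate}[(a)]
\item $\sum_{v\notin S}\gamma_v(n)\le cn$ for all $n\ge1$.
\item If $v\notin S$ and $p>ck$, then $|a_k|_v\le1$.
\item If $v\notin S$, $k\ge0$, and $n\ge1$, then
$$\log|a_k|_v\le\Big(1+\frac kn\Big)\big(\gamma_v(n)+c\log(np)\big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{i.} We may assume that the function is nonzero. Use the notation of Proposition \ref{prop:chud}, write $Y=\sum Y_kz^k$, and put
$$\beta_v(n)=\max_{k\le n}\log^+|B_k|_v .$$
Let $\alpha_1,\dots,\alpha_r\in\Q$ be the eigenvalues of $B_1(0)$, let $N$ be a common denominator for them, and choose an integer $m\ge\max(0,\alpha_1,\dots,\alpha_r)$.

Choose $S$ so that, for $v\notin S$, we have $p\nmid N$, $|B_1|_v\le1$, the vectors $Y_0,\dots,Y_m$ are $v$-integral, and the finite poles of $B_1$ are units at the places above $v$. Fix $v\notin S$. Since $|k!B_k|_v\le1$, we have $\beta_v(k)=0$ for $k<p$.

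\emph{ii.} The entries of $Y$ are linearly independent over $K(z)$. Give their span the norm $\|wY\|=|w|_v$, where $w\in K(z)^r$ is a row vector. The operators $\partial^j/j!$ do not increase the Gauss norm on $K(z)$. By the Leibniz rule, $\partial^j/j!$ therefore has norm at most $e^{\beta_v(j)}$ on this span.

Write $k=un+j$ with $0\le j<n$. Then
$$\frac{\partial^k}{k!}=\frac{(n!)^uj!}{k!}\Big(\frac{\partial^n}{n!}\Big)^u\frac{\partial^j}{j!}.$$
The $p$-adic valuation of $k!/((n!)^uj!)$ is at most $(us_p(n)+s_p(j))/(p-1)$, and hence at most $(u+1)(1+\log_pn)$. Consequently,
\begin{equation}\label{eq:subadd}
\beta_v(k)\le\Big(1+\frac kn\Big)\big(\beta_v(n)+\log(np)\big).
\end{equation}

\emph{iii.} Let $k>m$, and define
$$Q(X)=\prod_{i=1}^r\binom{X-\alpha_i}{k-m},\qquad Q(\vartheta)Y=GY,\quad G\in M_r(K(z)).$$
The polynomial $Q$ maps $\Z$ into $\Z_p$, so it is a $\Z_p$-linear combination of the $\binom Xj$ with $j\le rk$. Since $\binom{\vartheta}{j}=z^j\partial^j/j!$, we obtain $|G|_v\le e^{\beta_v(rk)}$. The finite poles of $G$ are among those of $B_1$, so the same bound holds for the Taylor coefficients $G_j$ of $G$ at $0$.

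Let $\mathcal{N}$ be the set of all $wY$ for which $w$ has no pole at $0$. On $z^j\mathcal{N}/z^{j+1}\mathcal{N}$, the operator $\vartheta$ acts through the matrix $j+B_1(0)$. By the Cayley--Hamilton theorem, $\prod_i(\vartheta-\alpha_i-j)$ maps $z^j\mathcal{N}$ into $z^{j+1}\mathcal{N}$. Using this for $j=0,\dots,k-m-1$, we see that $G$ vanishes to order at least $k-m$ at $0$. Comparing coefficients of $z^k$ in $Q(\vartheta)Y=GY$ gives
\begin{equation}\label{eq:Yk}
Q(k)Y_k=\sum_{j=0}^mG_{k-j}Y_j .
\end{equation}

\emph{iv.} For each $i$, the numbers $N(j-\alpha_i)$, $m<j\le k$, are positive integers not exceeding $C_0k$, where $C_0\ge1$ is independent of $k$ and $v$. They form an arithmetic progression whose difference is prime to $p$. At most $\lfloor(k-m)/p^s\rfloor+1$ of them are divisible by $p^s$, and none is if $p^s>C_0k$. Hence $Q(k)\ne0$, and its $p$-adic valuation is at most $r\lfloor\log_p(C_0k)\rfloor$.

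Since $a_k$ is the first entry of $Y_k$, equation \eqref{eq:Yk} yields
$$\log|a_k|_v\le\beta_v(rk)+r\lfloor\log_p(C_0k)\rfloor\log p .$$
The right side vanishes if $p>\max(r,C_0)k$, which proves (b). Now put $\gamma_v(n)=r\beta_v(n)$. For $c$ large enough, (c) follows from \eqref{eq:subadd} and the inequality $\log k\le\log n+k/n$, while (a) is Proposition \ref{prop:chud}. For $k\le m$, both (b) and (c) hold by the choice of $S$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $h$ be meromorphic on $\C$, with finitely many poles, and assume that $h$ is algebraic over $\E$. Then $qh\in\E$ for some nonzero $q\in\Qb[z]$. If $h$ is entire, then $h\in\E$.
\end{theorem}

\begin{proof}
We may assume that $h\ne0$. The second assertion follows from the first by removing the linear factors of $q$, one at a time, with Proposition \ref{prop:beukers}. For the first, we choose $q$ in part \emph{i}, bound the conjugates in part \emph{ii}, and bound the denominators in parts \emph{iii}--\emph{v}.

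\emph{i.} The Laurent series of $h$ at $0$ is algebraic over $\Qb((z))$. By Puiseux's theorem, its coefficients are algebraic numbers. By Theorem \ref{thm:holonomic}, there is a monic operator $L_0\in\C(z)[\partial]$ of least order annihilating $h$. It has coefficients in $\Qb(z)$, since a linear dependence over $\C(z)$ among elements of $\Qb((z))$ implies one over $\Qb(z)$. It is a right factor of the operator in Theorem \ref{thm:holonomic}, so its solutions are meromorphic on $\Ct$.

The poles of these solutions have bounded order. They lie above the singular points of $L_0$, which are algebraic and finite in number. Hence there is a nonzero $q\in\Qb[z]$ such that $qh$ is entire and $qy$ is holomorphic on $\Ct$ for every solution $y$. Replace $h$ by $qh$ and $L_0$ by $qL_0q^{-1}$. We shall prove that now $h\in\E$.

At a nonzero singular point $\alpha$, the operator $L_0$ has a basis of solutions in $\C[[z-\alpha]]$. Since $L_0$ and $\alpha$ are defined over $\Qb$, it also has one in $\Qb[[z-\alpha]]$. At ordinary points such a basis always exists. Thus we have the following property.
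\begin{quote}
$(*)$ After any embedding of $\Qb$ into $\C$ or $\C_p$, the operator $L_0$ has a basis of formal power series solutions at every nonzero point of that field.
\end{quote}

Let $P(T)=\sum_{i=0}^dA_iT^i\in\E[T]$ be a nonzero polynomial of least degree with $P(h)=0$. Then $P'(h)\ne0$. Write
$$h=\sum_{k\ge0}h_kz^k,\qquad b_k=k!\,h_k .$$
The equation $L_0h=0$ gives a linear recurrence for the $h_k$. Therefore a single number field $K$ contains the coefficients of $h$, $L_0$, and all the $A_i$.

We shall use the fact that, over $\C$ or $\C_p$, a formal power series which is algebraic over the convergent power series is convergent. This follows from the convergent form of Puiseux's theorem.

\emph{ii.} Let $\sigma$ be an embedding of $K$ into $\C$. The conjugate series $h^\sigma$ is a root of $P^\sigma\in\E[T]$, so it converges near $0$. By $(*)$ and Fuchs's criterion, each nonzero singular point of $L_0^\sigma$ is regular, and all solutions are holomorphic there. Consequently $h^\sigma$ extends to a holomorphic function on the simply connected surface $\Ct$. Since it is a power series near $0$, it is entire.

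By Proposition \ref{prop:type}, $h^\sigma$ has exponential type. There are finitely many $\sigma$, so there is $C>0$ with $|\sigma(b_k)|\le C^{k+1}$ for all $k$ and $\sigma$.

It remains to prove the condition on denominators. Since $K$ has bounded ramification and a bounded number of places over each prime, this condition is equivalent to
\begin{equation}\label{eq:goal}
\sum_v\delta_v(n)=O(n),\qquad\text{where }\ \delta_v(n)=\max_{k\le n}\log^+|b_k|_v
\end{equation}
and $v$ runs through the finite places of $K$.

\emph{iii.} Let $\kappa z^m$ be the lowest term of $P'(h)$, and let $\kappa'z^\nu$ be the lowest term of $A_d$. Apply Lemma \ref{lem:padic} to each $A_i$. By adding the numbers $\gamma_v(n)$ and enlarging $c$ and $S$, we obtain data that serve for all $i$. Enlarge $S$ once more so that, for $v\notin S$, we have $p>d$, the numbers $\kappa$ and $\kappa'$ are $v$-units, and $h_0,\dots,h_m$ are $v$-integral.

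Let $v\in S$. The $A_i$ converge $v$-adically near $0$, by the bound on their denominators, and hence so does $h$. Thus $\delta_v(n)=O(n)$ for each of these finitely many places.

Next let $v\notin S$ and $p>c(n+m)$. By Lemma \ref{lem:padic}(b), the Taylor coefficients of the $A_i$ are $v$-integral up to order $n+m$. For $k>m$, comparing coefficients of $z^{k+m}$ in $P(h)=0$ shows that $-\kappa h_k$ is the coefficient of $z^{k+m}$ in $P(\sum_{j<k}h_jz^j)$. By induction, $h_0,\dots,h_n$ are $v$-integral, and so $\delta_v(n)=0$.

\emph{iv.} Finally, let $v\notin S$ and $p\le c(n+m)$, and embed $K$ in $\C_p$ by means of $v$. Put
$$\omega=p^{-1/(p-1)},\qquad \varepsilon=\frac{\gamma_v(n)+c\log(np)}{n},$$
and choose $\rho\in p^{\Q}$ with $\omega e^{-3\varepsilon}\le\rho\le\omega e^{-2\varepsilon}$. For a series $f=\sum f_kz^k$ converging on $|z|\le\rho$, let $\|f\|_\rho=\max_k|f_k|_v\rho^k$. This norm is multiplicative.

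Write $A_i=\sum a_{i,k}z^k/k!$. Since $|k!|_v\ge\omega^k$, Lemma \ref{lem:padic}(c) gives
$$\Big|\frac{a_{i,k}}{k!}\Big|_v\rho^k\le e^{(n+k)\varepsilon}e^{-2k\varepsilon}.$$
Therefore each $A_i$ converges on $|z|\le\rho$, and
\begin{equation}\label{eq:Ai}
\|A_i\|_\rho\le e^{n\varepsilon}.
\end{equation}

We claim that $h$ also converges on $|z|\le\rho$. Put $N=d!$ and $z=t^N$, and let $\OO$ be the ring of series converging on $|t|\le\rho^{1/N}$. Let $Q$ be the minimal polynomial of $h\in\C_p[[t]]$ over $\Frac\OO$. It divides $P$, so its degree is less than $p$, and it splits over $\C_p((t))$ by Puiseux's theorem.

Let $t_0\neq0$ be a point of the disc. A root of $Q$ in the field of Puiseux series at $t_0$ defines an embedding of $(\Frac\OO)(h)$ into that field. The embedding commutes with $d/dz$, because derivations extend uniquely to algebraic extensions. The root is therefore a solution of $L_0$. Since $z-t_0^N$ is a local parameter at $t_0$, property $(*)$ shows that the root lies in $\C_p[[t-t_0]]$.

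Theorem \ref{thm:tame} now gives $h\in\Frac\OO$. We have also seen that $h$ has no pole in the disc. Hence $h\in\OO$, which proves the claim.

\emph{v.} If $\|h\|_\rho\ge1$, then $P(h)=0$ implies $\|A_d\|_\rho\|h\|_\rho\le\max_i\|A_i\|_\rho$. Moreover $\|A_d\|_\rho\ge\rho^\nu$, since $\kappa'$ is a $v$-unit. By \eqref{eq:Ai}, we obtain in every case
$$\|h\|_\rho\le\rho^{-\nu}e^{n\varepsilon}.$$
For $k\le n$ we have $|k!|_v\,\omega^{-k}=p^{s_p(k)/(p-1)}\le pn$. Also $\omega\ge1/2$. Thus
$$|b_k|_v\le|k!|_v\,\rho^{-k}\|h\|_\rho\le 2^\nu pn\,e^{(4n+3\nu)\varepsilon}.$$
It follows that
$$\delta_v(n)\le C_1\big(\gamma_v(n)+\log(np)\big),$$
where $C_1$ is independent of $v$ and $n$.

Sum this over the places $v\notin S$ with $p\le c(n+m)$. The terms $\gamma_v(n)$ contribute $O(n)$ by Lemma \ref{lem:padic}(a). By Chebyshev's estimate there are $O(n/\log n)$ such places, so the terms $\log(np)$ also contribute $O(n)$. Together with part \emph{iii}, this proves \eqref{eq:goal}. Hence $h\in\E$.
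\end{proof}

\section{Jossen's Conjecture and the Zeros of $E$-Functions}

\begin{corollary}[Jossen's conjecture]
Let $f,g\in\E$ with $g\neq0$. If $f/g$ is entire, then $f/g\in\E$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} to the equation $gh-f=0$.
\end{proof}

\begin{corollary}
Let $f\in\E\setminus\{0\}$ and $m\ge1$. Then $f$ is the $m$th power of an $E$-function if and only if the multiplicity of every zero of $f$ is divisible by $m$.
\end{corollary}

\begin{proof}
The condition is clearly necessary. If it holds, then $f=h^m$ for an entire function $h$, and $h\in\E$ by Theorem \ref{thm:main}.
\end{proof}

\begin{corollary}
The field $\Frac\E$ is algebraically closed in the field of meromorphic functions on $\C$.
\end{corollary}

\begin{proof}
Let $h$ be any meromorphic solution of \eqref{eq:P}. By Proposition \ref{prop:type}, $A_dh$ is entire. It is algebraic over $\E$, so it belongs to $\E$ by Theorem \ref{thm:main}.
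\end{proof}

\begin{corollary}
Let $f,g\in\E\setminus\{0\}$, and let $Z$ be the set of zeros of $g$ that are not zeros of $f$.
\begin{enumerate}[(a)]
\item If $Z$ is empty, then $g$ divides a power of $f$ in $\E$.
\item If $Z$ contains a transcendental number, then $Z$ is infinite.
\end{enumerate}
\end{corollary}

\begin{proof}
At an ordinary point of a differential equation for $g$, the order of vanishing of $g$ is less than the order of the equation. There are finitely many other points, so the multiplicities of the zeros of $g$ are bounded by some $N\ge1$. The set of poles of $f^N/g$ is then exactly $Z$.

If $Z$ is empty, then $f^N/g\in\E$ by Theorem \ref{thm:main}. If $Z$ is finite, the same theorem shows that $qf^N/g$ is entire for some nonzero $q\in\Qb[z]$, and so $Z\subseteq\Qb$.
\end{proof}

\begin{remark}\label{rem:limits}
\emph{(a)} Jossen's companion statement predicts that two $E$-functions with a common zero have a common nonunit factor in $\E$; see \cite{FR2}. It is related to the conjectures of Shapiro and Schanuel. Our hypotheses concern all but finitely many zeros of a function, and we obtain nothing from a single common zero.

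\emph{(b)} We do not prove Theorem \ref{thm:holonomic} for arbitrary holonomic coefficients $A_i$. When exponentials of different orders, such as $e^z$ and $e^{z^2}$, occur together, the sectors provided by summation can be too narrow for part \emph{iv} of the proof of Theorem \ref{thm:sector}.
\end{remark}

\end{document}
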